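\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\qedsymbol}{$\blacksquare$}

\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\I}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\PSL}{PSL}
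\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title[Prime II$_1$ factors from lattices of arbitrary rank]
{Prime II$_1$ factors from irreducible lattices in semisimple groups of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $L(\Gamma)$ is prime for every icc irreducible lattice $\Gamma$ in a product of isotropic almost simple groups over local fields, whatever their ranks and characteristics. In particular, $L(\PSL_n(\Z))$ is prime for all $n\geq2$. More generally, let $\Gamma$ be an icc group measure equivalent to a lattice in a product of such groups and of non-amenable biexact groups. Then every tensor product decomposition of $L(\Gamma)$ comes from a direct product decomposition of $\Gamma$. The proofs rest on a rank inequality for embeddings, which also shows that $L(\PSL_n(\Z))$ does not embed into $L(\PSL_m(\Z))$ when $n>m$.
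\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and statement of results}
A II$_1$ factor is {\it prime} when it cannot be written as $P_1\ovt P_2$ with $P_1$ and $P_2$ both II$_1$ factors. The first examples came from free groups \cite{Po83,Ge98}. Ozawa's solidity theorem \cite{Oz04} gave primeness for all non-amenable icc biexact groups, hence for lattices in simple Lie groups of rank one, and Ozawa and Popa proved unique prime factorization for products of these groups \cite{OP04}.

In higher rank, Drimbe, Hoff and Ioana \cite{DHI19} proved that $L(\Gamma)$ is prime when $\Gamma$ is an icc irreducible lattice in a product of simple Lie groups, each of rank one. They deduced this from a description of the tensor decompositions of $L(\Gamma)$ for groups $\Gamma$ that are measure equivalent to a product of hyperbolic groups. Their method relies on relative strong solidity, and it does not apply once a simple factor has rank at least two. The general case, and that of $\PSL_n(\Z)$ for $n\geq3$ in particular, is the primeness part of \cite[Problem V]{Io18}. More recently, Ding and Drimbe \cite{DD25} classified the icc product groups that are measure equivalent to a product of biexact groups, and Chifan \cite{Ch26} proved primeness for exact icc acylindrically hyperbolic groups. The rigidity theorem for property (T) lattices in \cite{OA26} is discussed in Remark \ref{R:compare}.

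We settle the primeness problem for all irreducible lattices. The ambient groups are the following.

\begin{definition}\label{D:class}
Let $\mathscr G$ be the class of finite products $G=G_1\times\dots\times G_n$, $n\geq 1$, in which each $G_i$ is of one of two types.
\begin{enumerate}
\item {\bf Algebraic type.} $G_i=\mathbf G_i(\Bbbk_i)$, where $\Bbbk_i$ is a local field of any characteristic and $\mathbf G_i$ is a connected, almost $\Bbbk_i$-simple, $\Bbbk_i$-isotropic algebraic group. We let $\rk G_i$ be its $\Bbbk_i$-rank.
\item {\bf Biexact type.} $G_i$ is a countable non-amenable biexact group, for instance a non-elementary hyperbolic group. We let $\rk G_i=1$.
\end{enumerate}
Put $\rk G=\sum_i\rk G_i$ and $G_S=\prod_{i\in S}G_i$. A lattice $\Gamma<G$ is {\bf irreducible} if $(\Gamma\cap G_{S_1})(\Gamma\cap G_{S_2})$ has infinite index in $\Gamma$ for every partition of $\{1,\dots,n\}$ into non-empty sets $S_1,S_2$.
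\end{definition}

\begin{main}\label{A}
Let $\Gamma$ be an icc irreducible lattice in a finite product of groups of algebraic type. Then $L(\Gamma)$ is prime.

In particular, this holds for every icc irreducible lattice in a connected semisimple Lie group with finite center and no compact factors.
\end{main}

\begin{mcor}\label{B}
For every $n\geq2$, the II$_1$ factor $L(\PSL_n(\Z))$ is prime. So is $L(\PSL_n(\mathcal O_S))$, where $\mathcal O_S$ is the ring of $S$-integers of a global field and $S$ is a finite non-empty set of places containing the archimedean ones.
\end{mcor}

Theorem \ref{A} follows from a classification of tensor product decompositions.

\begin{main}\label{C}
Let $\Gamma$ be a countable icc group which is measure equivalent to a lattice in $G=G_1\times\dots\times G_n\in\mathscr G$, and let $L(\Gamma)=P_1\ovt P_2$ with $P_1,P_2$ II$_1$ factors.

Then there are a decomposition $\Gamma=\Gamma_1\times\Gamma_2$, a partition $S_1\sqcup S_2=\{1,\dots,n\}$, a number $t>0$, an identification $L(\Gamma)=P_1^t\ovt P_2^{1/t}$ and a unitary $u\in L(\Gamma)$ such that
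\begin{enumerate}
\item $P_1^t=uL(\Gamma_1)u^*$ and $P_2^{1/t}=uL(\Gamma_2)u^*$;
\item for $j=1,2$, the group $\Gamma_j$ is measure equivalent to every lattice in $G_{S_j}$.
\end{enumerate}
\end{main}

When all the $G_i$ are hyperbolic groups, this is \cite[Theorem C]{DHI19}. Theorem \ref{C} admits simple factors of any rank. It also admits biexact groups that are not weakly amenable, such as $\Z^2\rtimes\mathrm{SL}_2(\Z)$. It gives unique prime factorization in the following form.

\begin{mcor}\label{D}
Let each of the icc groups $\Gamma_1,\dots,\Gamma_m$ be either a lattice as in Theorem \ref{A} or a non-amenable biexact group. Suppose that $L(\Gamma_1)\ovt\cdots\ovt L(\Gamma_m)=P_1\ovt\cdots\ovt P_l$, where the $P_j$ are II$_1$ factors.

Then there are a partition $I_1\sqcup\dots\sqcup I_l=\{1,\dots,m\}$ and numbers $t_j>0$ with $t_1\cdots t_l=1$ such that, up to unitary conjugacy, $P_j^{t_j}=\overline{\bigotimes}_{i\in I_j}L(\Gamma_i)$ for every $j$.
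\end{mcor}

The main tool is an inequality between ranks. Here is its simplest consequence; no finite index assumption is made.

\begin{main}\label{E}
Let $G,H\in\mathscr G$, let $\Gamma$ be measure equivalent to a lattice in $G$, and let $\Lambda<H$ be a discrete subgroup. If $L(\Gamma)$ embeds into a corner of $L(\Lambda)\otimes\mathbb M_d(\mathbb C)$ for some $d$, then $\rk G\leq\rk H$.

In particular, if $n>m\geq 2$, then $L(\PSL_n(\Z))$ embeds into no amplification of $L(\PSL_m(\Z))$.
\end{main}

The method also applies to group measure space factors.

\begin{main}\label{F}
Let $\Gamma$ be an icc lattice in a single group of algebraic type, for instance $\Gamma=\PSL_n(\Z)$. Then $L^\infty(X)\rtimes\Gamma$ is prime for every free ergodic probability measure preserving action $\Gamma\curvearrowright X$.
\end{main}

\begin{remark}\label{R:compare}
The preprint \cite{OA26} classifies the finite index bimodules of factors arising from property (T) lattices over local fields of characteristic zero. Reducible lattices are allowed there. One should therefore be able to derive Theorem \ref{A} for that class by applying the classification to the partial flip of $L(\Gamma\times\Gamma)$ described below. We use no result of \cite{OA26}. Our theorems need neither property (T) nor characteristic zero, and they cover whole measure equivalence classes, embeddings of infinite index and crossed products. For example, irreducible lattices in $\mathrm{SO}(4,1)\times\mathrm{SO}(3,2)$ and the groups $\PSL_n(\mathbb F_q[t])$, $n\geq3$, lie outside both \cite{DHI19} and \cite{OA26}. We do not address the part of \cite[Problem V]{Io18} that concerns Cartan subalgebras.
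\end{remark}

\subsection{Comments on the proof of Theorem \ref{C}}
Suppose for simplicity that $\Gamma$ is a lattice in a simple group $G$ of rank $r$. Say informally that a large element of $G$ has {\it level} $k$ if exactly $k$ simple roots are large on its Cartan projection.

Consider first an embedding of $L(\Gamma)$ into $L(\Lambda)$, where $\Lambda$ is another lattice. By induction from $\Gamma$ to $G$, each $g\in G$ gives a unitary in $L^\infty(G/\Gamma)\ovt L(\Lambda)$, and hence a probability distribution of Fourier indices in $\Lambda$. We show that multiplying $g$ by a suitable element of a non-amenable group commuting with $g$ raises the level of these indices by at least one. Along a maximal chain of Levi subgroups of $G$ this can be done $r$ times, which gives Theorem \ref{E}.

Now let $M=L(\Gamma)=P_1\ovt P_2$. Exchanging the two copies of $P_2$ defines an automorphism of $M\ovt M=L(\Gamma\times\Gamma)$, the {\it partial flip}. Its source and target both have rank $2r$, so none of the $2r$ steps can gain two levels. The first step would gain two if the Fourier indices went to infinity in both copies of $\Gamma$. They must therefore stay bounded in one copy. By the Howe--Moore theorem, this forces a corner of $M$ to embed into $P_1$ or $P_2$, which is absurd. When $G$ has several factors, the same argument assigns each of them to $P_1$ or to $P_2$. We then construct subgroups of $\Gamma$ to which \cite[Theorem 6.1]{DHI19} applies.

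Several ideas come from earlier work. Inducing to the ambient group and counting the large Cartan gaps of Fourier indices was suggested by the outline of the proof in \cite{OA26}. The use of partial flips to study tensor decompositions is due to Isono and Marrakchi \cite{IM22}. The step that raises the level extends Ozawa's solidity argument \cite{Oz04}, in the spectral gap form given to it in \cite{CS13}. The ideals of sets that measure the level are related to the boundary pieces of \cite{BIP21}, and the limit measures used to study them are those of the Furstenberg--Moore compactification \cite{Mo64}. A method based on filtrations has also been used for mapping class groups; see the introduction of \cite{Ch26}. Finally, Step 3 in Section \ref{S:tensor} adapts an argument of Ioana \cite{Io12}; compare \cite[Theorem 4.1]{DHI19}.

\subsection{Organization of the paper}
Section 2 collects preliminaries. Section 3 makes the notion of level precise, and Section 4 proves the rank inequality. Section 5 passes from tensor decompositions to subgroups. The results stated above are proved in Section 6.

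\section{Preliminaries}

\subsection{Terminology}
Tracial von Neumann algebras have separable predual, and locally compact groups are second countable. Measurable sets and functions are taken modulo null sets. The left regular representation of $G$ is denoted by $\lambda_G$, or by $\lambda$. For an inclusion $Q\subset M$ of tracial von Neumann algebras, $\langle M,e_Q\rangle=(JQJ)'$ is the basic construction and $\Tr$ is its canonical trace. For $T\in\langle M,e_Q\rangle$ and $x\in M\subset L^2(M)$ we have
\begin{equation}\label{E:basic}
\langle Tx,x\rangle=\Tr(Txe_Qx^*),\qquad\text{and hence}\qquad \|T(x)\|_2\leq\|T\|_{2,\Tr}\|x\|.
\end{equation}
If $N=B\rtimes\Lambda$ has canonical unitaries $(v_h)_{h\in\Lambda}$ and $S\subset\Lambda$, then $\Pi_S$ is the orthogonal projection of $L^2(N)$ onto the closed span of $\{Bv_h\mid h\in S\}$.

Given a unitary representation of a group $H$, we write $\av_H$ for the orthogonal projection onto the invariant vectors. The vector $\av_H\zeta$ lies in the closed convex hull of the orbit of $\zeta$. So $\av_H$ preserves positivity when the representation comes from a measure preserving or trace preserving action.

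A countable group $\Lambda$ is {\it biexact} if it is exact and there is a map $\mu:\Lambda\to\Prob(\Lambda)$ with $\lim_{h\to\infty}\|\mu(sht)-s\mu(h)\|_1=0$ for all $s,t\in\Lambda$ \cite[Chapter 15]{BO08}. Discrete subgroups of groups in $\mathscr G$ are exact, by the permanence results of \cite{KW99}. If $\Lambda$ is exact and $B$ is abelian, then the reduced crossed product $B\rtimes_r\Lambda$ is exact, hence locally reflexive \cite[Chapters 9 and 10]{BO08}. As in \cite{Oz04}, we use this in the following form.

\begin{lemma}\label{L:locref}
Let $\Lambda$ be exact, $B$ abelian, and $\mathcal E\subset B\rtimes\Lambda$ a finite dimensional subspace. Then the inclusion of $\mathcal E$ is a pointwise $\|\cdot\|_2$-limit of complete contractions $\mathcal E\to B\rtimes_r\Lambda$.
\end{lemma}

\subsection{Intertwining-by-bimodules}
Let $P,Q\subset M$ be von Neumann subalgebras. By Popa's theorem \cite[Theorem 2.1 and Corollary 2.3]{Po06}, the following conditions are equivalent:
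\begin{itemize}
\item $P'\cap\langle M,e_Q\rangle$ contains a non-zero positive element of finite trace;
\item no sequence $u_n\in\mathcal U(P)$ satisfies $\|E_Q(au_nb)\|_2\to0$ for all $a,b\in M$.
\end{itemize}
We then write $P\prec_MQ$. In this case a corner of $P$ admits a non-zero normal $*$-homomorphism into $Q$. We write $P\prec^s_MQ$ if $Pp'\prec_MQ$ for every non-zero projection $p'\in P'\cap M$, that is, if the positive element above can be found under every such $p'$. By \cite[Lemma 3.5]{Va08},
\begin{equation}\label{E:comm}
P\prec_MQ\quad\Longrightarrow\quad Q'\cap M\prec_MP'\cap M.
\end{equation}

\begin{theorem}[{\cite[Theorem 6.1]{DHI19}}]\label{T:DHI}
Let $\Gamma$ be icc and $M=L(\Gamma)=P_1\ovt P_2$. Suppose that $\Sigma_1,\Sigma_2<\Gamma$ satisfy $P_j\prec^s_ML(\Sigma_j)$ and $L(\Sigma_j)\prec^s_MP_j$ for $j=1,2$. Then $\Gamma=\Gamma_1\times\Gamma_2$, where $\Gamma_j$ is commensurable with a conjugate of $\Sigma_j$, and conclusion (1) of Theorem \ref{C} holds for some $t>0$ and some unitary $u\in M$.
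\end{theorem}

\subsection{Couplings}\label{SS:couplings}
Let $\Gamma$ be countable and $G$ locally compact and unimodular. A {\it coupling} of $\Gamma$ with $G$ is a non-zero standard measure space $(\Omega,m)$ with commuting measure preserving actions of $G$ on the left and $\Gamma$ on the right, such that
$$\Omega\cong G\times X\ \text{ as a $G$-space},\qquad \Omega\cong Y\times\Gamma\ \text{ as a $\Gamma$-space},$$
where $X$ and $Y$ have finite measure. We normalize $Y$ to have measure $1$. The induced actions of $\Gamma$ on $X$ and of $G$ on $Y$ preserve the measures, and
$$g(y,s)=(gy,c(g,y)s)$$
for a cocycle $c:G\times Y\to\Gamma$. The Koopman representation $\lambda^\Omega$ of $G$ on $L^2(\Omega)$ is a multiple of $\lambda_G$. If $K\subset G$ is compact, so is $\{\lambda^\Omega_g1_{Y\times\{e\}}\mid g\in K\}$. Hence for each $\eps>0$ there is a finite set $\Phi\subset\Gamma$ with
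\begin{equation}\label{E:tight}
m(\{y\in Y\mid c(g,y)\notin\Phi\})\leq\eps^2\qquad\text{for all }g\in K.
\end{equation}

If $\Gamma$ is measure equivalent to a lattice $\Lambda<G$, there is an ergodic coupling $\Omega_0$ of $\Gamma$ with $\Lambda$ \cite{Fu99a}. Then $G\times_\Lambda\Omega_0$ is a coupling of $\Gamma$ with $G$ for which $G\curvearrowright Y$ is ergodic. Conversely, a coupling with $G$ is also a coupling with each lattice in $G$.

\subsection{Groups of algebraic type}\label{SS:alg}
We recall some structure theory; see \cite[Chapter I]{Ma91} and \cite{Ti79}. Let $H$ be the group of points of a connected reductive group over a local field $\Bbbk$. It has a compact subgroup $K$ which is transitive on $H/Q$ for every parabolic subgroup $Q$. The $K$-invariant probability measure on $H/Q$ vanishes on proper subvarieties. It is quasi-invariant under $H$, with a continuous positive Radon--Nikodym cocycle.

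Let $G=\mathbf G(\Bbbk)$ be of algebraic type. Fix a maximal split torus and a set $\Delta$ of simple roots, so that $|\Delta|=\rk G$. For $I\subset\Delta$, let $\mathbf S_I$ be the split torus $(\bigcap_{\alpha\in\Delta\setminus I}\ker\alpha)^\circ$, and put
$$A_I=\{a\in\mathbf S_I(\Bbbk)\mid |\alpha(a)|\geq1\text{ for all }\alpha\in I\}.$$
Let $L_I$ be the centralizer of $\mathbf S_I$ in $G$, let $Q_I=L_IU_I$ be the corresponding standard parabolic subgroup, and let $U_I^-$ be the opposite unipotent radical. Thus $L_\emptyset=G$, and $Q_\Delta$ is a minimal parabolic subgroup, which is amenable. We use the following facts.
\begin{enumerate}
\item[(F1)] The homomorphism $a\mapsto(\log|\alpha(a)|)_{\alpha\in I}$ on $\mathbf S_I(\Bbbk)$ is proper, and the image of $A_I$ is coarsely dense in $[0,\infty)^I$. Also, $G=CA_\Delta C$ for some compact set $C$.
\item[(F2)] The map $(u,z)\mapsto uz$ identifies $U_I^-\times Q_I/Q_\Delta$ with a conull open subset of $G/Q_\Delta$. Both $A_I$ and $U_I$ act trivially on $Q_I/Q_\Delta$. If $a_n\in A_I$ and $|\alpha(a_n)|\to\infty$ for all $\alpha\in I$, then $a_nua_n^{-1}\to e$ for all $u\in U_I^-$.
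\item[(F3)] There is a closed normal cocompact subgroup $G^+<G$ such that, in any unitary representation of $G$, a vector fixed by a non-compact closed subgroup is fixed by $G^+$ \cite{HM79}.
\end{enumerate}

\section{From biexactness to filtrations}

The goal of this section is to show that a group in $\mathscr G$ of rank $r$ satisfies an $r$-step version of biexactness.

\subsection{Filtrations and their permanence properties}
Let $H$ be a unimodular locally compact group. An {\it ideal} is a non-empty family of subsets of $H$ which is closed under taking subsets, under finite unions, and under $S\mapsto CSC$ for compact $C\subset H$.

\begin{definition}\label{D:filt}
A {\bf filtration of length $r$} on $H$ is a chain of ideals
$$\{\emptyset\}=\I_{-1}\subset\I_0\subset\dots\subset\I_r$$
such that $\I_0$ consists of the relatively compact sets, $H\in\I_r$, and the following holds. For all $0\leq k\leq r$ and $S\in\I_k$ there is $\kappa>0$ such that, given a compact set $C\subset H$ and $\delta>0$, one can find $T\in\I_{k-1}$ and maps $\xi,\eta$ from $H$ to the positive part of the unit ball of $L^2(H)$ satisfying
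\begin{enumerate}
\item[(a)] $\|\xi(sh)-\lambda_s\xi(h)\|\leq\delta$ and $\|\eta(hs)-\eta(h)\|\leq\delta$ for all $s\in C$ and $h\in H\setminus T$;
\item[(b)] $\langle\xi(h),\eta(h)\rangle\geq\kappa$ for all $h\in S\setminus T$;
\item[(c)] $\xi$ and $\eta$ vanish outside some member of $\I_k$.
\end{enumerate}
\end{definition}

It is essential that $\kappa$ does not depend on $C$ and $\delta$. We always take $C$ symmetric and containing $e$.

\begin{remark}\label{R:reduce}
Three observations shorten the verification.

(1) If the condition holds for $S_1,\dots,S_d$, then it holds for every subset of their union. Indeed, average the maps $\xi$, average the maps $\eta$, and take the union of the sets $T$. By positivity, $\kappa=d^{-2}\min_i\kappa_i$ works.

(2) Let $n=\lceil1/\delta\rceil$. It suffices to obtain (b), and to obtain (a) for $h\in C^nSC^n\setminus T$. To see this, put $\chi=\frac1n\sum_{j=0}^{n-1}1_{C^jSC^j}$. This function equals $1$ on $S$, vanishes outside $C^{n-1}SC^{n-1}$, and changes by at most $\delta$ under left or right multiplication by an element of $C$. So $\chi\xi$ and $\chi\eta$ satisfy (a), (b) and (c), with $2\delta$ in place of $\delta$.

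(3) The condition always holds for $k=0$. Fix a strictly positive unit vector $\varphi\in L^2(H)$, and apply (2) with $\xi(h)=\lambda_h\varphi$, $\eta(h)=\varphi$ and $T=\emptyset$.
\end{remark}

\begin{lemma}\label{L:perm}
\begin{enumerate}
\item Finite groups have a filtration of length $0$, and biexact groups have one of length $1$.
\item If $H'$ and $H''$ have filtrations of lengths $r'$ and $r''$, then $H'\times H''$ has one of length $r'+r''$, in which $\I_k$ is generated by the sets $S'\times S''$ with $S'\in\I'_i$, $S''\in\I''_j$ and $i+j=k$.
\item If $H$ has a filtration of length $r$, then so does every discrete subgroup $\Lambda<H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The level $k=0$ is covered by Remark \ref{R:reduce}(3). For a biexact group and $k=1$, take $\xi(h)=\eta(h)=\mu(h)^{1/2}$ and a large finite set $T$.

(2) By Remark \ref{R:reduce}(1) we may assume that $S=S'\times S''$. We may also assume that $C=C'\times C''$. Take data $\kappa',T',\xi',\eta'$ for $S'$. Choose $R'\in\I_i'$ containing $S'$ such that $\xi'$ and $\eta'$ vanish on $C'hC'$ whenever $h\notin R'$. Do the same for $S''$, and put
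$$\xi=\xi'\otimes\xi'',\qquad\eta=\eta'\otimes\eta'',\qquad T=(T'\times R'')\cup(R'\times T'')\in\I_{k-1}.$$
If $h\notin R'\times R''$, all the vectors in (a) vanish. If $h=(h',h'')\in(R'\times R'')\setminus T$, then $h'\notin T'$ and $h''\notin T''$. So (a) holds with $2\delta$ and (b) holds with $\kappa'\kappa''$. Condition (c) is clear.

(3) Intersect the members of the ideals with $\Lambda$. Let $Z\subset H$ be a Borel set with $H=\bigsqcup_{s\in\Lambda}sZ$, and compose $\xi$ and $\eta$ with the map $f\mapsto(\|f|_{sZ}\|_2)_{s\in\Lambda}$ from $L^2(H)$ to $\ell^2(\Lambda)$. This map is $\Lambda$-equivariant, preserves norms, is $1$-Lipschitz, and does not decrease inner products of positive functions.
\end{proof}

\subsection{The filtration of an algebraic group}

\begin{proposition}\label{P:alg}
A group $G$ of algebraic type has a filtration of length $\rk G$. Consequently, every discrete subgroup of a group $G\in\mathscr G$ has a filtration of length $\rk G$.
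\end{proposition}

\begin{proof}
The second assertion follows from the first and Lemma \ref{L:perm}. For the first, let $\I_k$ be the ideal generated by the sets $A_I$ with $|I|=k$. These ideals increase with $k$, $\I_0$ consists of the relatively compact sets, and $G\in\I_{|\Delta|}$ by (F1). By Remark \ref{R:reduce} it is enough to treat $S=C_0A_IC_0$, with $C_0$ compact and $|I|=k\geq1$. By (F1), for each $R>0$,
$$A_I(R)=\{a\in A_I\mid|\alpha(a)|\leq R\text{ for some }\alpha\in I\}\in\I_{k-1}.$$
Let $\nu$ be the $K$-invariant probability measure on $\mathcal F=G/Q_\Delta$. We view $\mathcal F$ as fibered over $G/Q_I$, and give $\Prob(\mathcal F)$ the weak$^*$ topology.

\smallskip
{\bf Claim.} There are a continuous map $x\mapsto\theta_x$ from $G/Q_I$ to $\Prob(\mathcal F)$ and a constant $\kappa_0>0$ with the following property. Let $h_R=c_Ra_Rc_R'$, where $c_R\to c$, the sequence $(c_R')$ is bounded, and $a_R\in A_I\setminus A_I(R)$. Then every limit point $\sigma$ of $h_R\nu$, as $R\to\infty$, is carried by the fiber over $cQ_I$. If moreover $c_R,c_R'\in C_0$, then $\sigma\geq\kappa_0\theta_{cQ_I}$.

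\smallskip
{\it Proof of the claim.} Let $\nu_I$ be the image of $\nu$ under the retraction $uz\mapsto z$ onto $Q_I/Q_\Delta$ given by (F2). By (F2), $a_R\nu\to\nu_I$. The measures $c_R'\nu$ lie between $d^{-1}\nu$ and $d\nu$, where $d$ depends only on a compact set containing the $c_R'$. Therefore
$$d^{-1}c\nu_I\leq\sigma\leq d\,c\nu_I,$$
which gives the first assertion.

The retraction commutes with $L_I$, and $U_I$ fixes $\nu_I$. It follows that $q\nu_I$ lies between two fixed positive multiples of $\nu_I$ when $q$ ranges over a compact subset of $Q_I$. For $g\in K$ put
$$\theta_{gQ_I}=\int_{K\cap Q_I}gq\nu_I\,dq .$$
This is well defined and continuous on $K/(K\cap Q_I)=G/Q_I$. Any $c\in C_0$ can be written as $gq_0$, with $g\in K$ and $q_0$ in the compact set $Q_I\cap KC_0$. Hence $c\nu_I$ dominates a fixed positive multiple of $\theta_{cQ_I}$, and the claim follows. \hfill$\square$

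\smallskip
We show that $\kappa=\frac12\sqrt{\kappa_0}$ works. Fix $C$ and $\delta$. Since $Q_\Delta$ is amenable, it carries a probability measure $f$ which is left invariant under $K\cap Q_\Delta$ and satisfies $\|qf-f\|\leq\delta^2$ for all $q\in Q_\Delta\cap KCK$. Fix a probability density $\varphi\in L^1(G)$, and put $f_{gQ_\Delta}=\lambda_g(f*\varphi)$ for $g\in K$. Then $z\mapsto f_z$ is a continuous map from $\mathcal F$ to the probability densities in $L^1(G)$, and $\|f_{sz}-\lambda_sf_z\|_1\leq\delta^2$ for $s\in C$. Define
$$\Psi(\sigma)=\Big(\int_{\mathcal F}f_z\,d\sigma(z)\Big)^{1/2}\in L^2(G),\qquad\sigma\in\Prob(\mathcal F).$$
By the inequality $\|\sqrt a-\sqrt b\|_2^2\leq\|a-b\|_1$, the map $\Psi$ is continuous, and $\xi(h)=\Psi(h\nu)$ satisfies the first half of (a) for all $h\in G$. Note also that $\sigma\geq\kappa_0\sigma'$ implies $\langle\Psi(\sigma),\Psi(\sigma')\rangle\geq2\kappa$.

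Let $n=\lceil1/\delta\rceil$ and $C_1=C^{n+1}C_0C^{n+1}$. For each $h\in C_1A_IC_1$ choose a decomposition $h=cac'$ with $c,c'\in C_1$ and $a\in A_I$, and put
$$x(h)=cQ_I,\qquad \eta(h)=\Psi(\theta_{x(h)}).$$
Let $\eta=0$ elsewhere, and put $T_R=C_1A_I(R)C_1C\in\I_{k-1}$. By Remark \ref{R:reduce}(2), it remains to show that, for large $R$, condition (b) holds on $S\setminus T_R$ and the second half of (a) holds on $C^nSC^n\setminus T_R$.

Let $h_R\in C^nSC^n\setminus T_R$ and $s_R\in C$, with $R\to\infty$. In any decomposition of $h_R$ or $h_Rs_R$ in $C_1A_IC_1$, the middle factor lies outside $A_I(R)$. Pass to a subsequence along which $x(h_R)\to x$, $x(h_Rs_R)\to x'$, $h_R\nu\to\sigma$ and $h_Rs_R\nu\to\sigma'$. Apply the claim to the chosen decomposition of $h_Rs_R$, and to the chosen decomposition of $h_R$ multiplied on the right by $s_R$. It shows that $\sigma'$ is carried by the fiber over $x'$ and also by the fiber over $x$. So $x=x'$, and $\|\eta(h_Rs_R)-\eta(h_R)\|\to0$.

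Likewise, $\sigma$ is carried by the fiber over $x$. If $h_R\in S$, we can also apply the claim, along a further subsequence, to decompositions in $C_0A_IC_0$. This gives $\sigma\geq\kappa_0\theta_x$, so $\lim_R\langle\xi(h_R),\eta(h_R)\rangle\geq2\kappa$. As the sequences $(h_R)$ and $(s_R)$ were arbitrary, both conditions hold for large $R$.
\end{proof}

\section{A rank inequality for embeddings}

Filtrations bound the rank of the target of an embedding from above. In this section we introduce a lower bound for the rank of the source, and compare the two in Theorem \ref{T:rank}.

\subsection{Chains}

\begin{definition}\label{D:chain}
A {\bf chain of length $s$} in a locally compact group $G$ consists of subgroups $D_1,\dots,D_s$ and compact subgroups $K_1,\dots,K_s$ such that
\begin{enumerate}
\item $D_j$ and $K_j$ commute with $D_i$ whenever $i<j$;
\item for every $j$ and $\eps>0$ there is a finitely supported probability measure $\mu$ on $K_jD_jK_j$ with $\|\lambda_G(\mu)\|\leq\eps$.
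\end{enumerate}
\end{definition}

\begin{lemma}\label{L:chain}
Let $G=G_1\times\dots\times G_n\in\mathscr G$ and $1\leq i\leq n$. Then $G$ has a chain of length $\rk G$ whose first group $D_1$ is contained in $G_i$ and has the following property.

$(*)$ Let $\beta$ be a continuous trace preserving action of $G_i$ on a semifinite von Neumann algebra $\cN$. If $T,T'\in L^2(\cN)_+$ and $\inf_{a\in D_1}\langle\beta_a(T),T'\rangle>0$, then $G_i$ fixes a non-zero element of $L^2(\cN)_+$.
\end{lemma}

\begin{proof}
The restriction of $\lambda_G$ to a closed subgroup $H$ is a multiple of $\lambda_H$. Chains in the factors can therefore be concatenated in any order, and we may assume that $G=G_i$. In the situation of $(*)$, the vector $\av_{D_1}T$ is positive and non-zero. So if $G$ is of biexact type, $D_1=G$ and $K_1=\{e\}$ work, by Kesten's criterion.

Let $G$ be of algebraic type. Write $\Delta=\{\alpha_1,\dots,\alpha_r\}$ and $I_j=\{\alpha_1,\dots,\alpha_j\}$. Choose $a_j\in A_{\{\alpha_j\}}$ with $|\alpha_j(a_j)|>1$, and let $D_j=\langle a_j\rangle$. Let $K_j$ be a compact subgroup of the reductive group $L_{I_{j-1}}$ as in Section \ref{SS:alg}. The group $L_{I_{j-1}}$ contains $a_j$ and centralizes $a_1,\dots,a_{j-1}$, so condition (1) holds. By (F3), $\av_{D_1}T$ is fixed by $G^+$. Averaging it over the compact group $G/G^+$ gives $(*)$.

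To check (2), put $H=L_{I_{j-1}}$, $K=K_j$ and $Q=H\cap Q_{I_j}$. Then $Q$ is a proper parabolic subgroup of $H$. Let $\nu$ be the $K$-invariant probability measure on $H/Q$, let $\sigma$ be the quasi-regular representation on $L^2(H/Q,\nu)$, and put
$$\Xi(h)=\langle\sigma(h)1,1\rangle=\int\Big(\frac{d(h\nu)}{d\nu}\Big)^{1/2}d\nu>0.$$
The element $a_j$ contracts the unipotent radical opposite to $Q$, so $a_j^n\nu$ converges to a point mass. As $\nu$ has no atoms, $\Xi(a_j^n)\to0$. Fix $a=a_j^n$ with $2\Xi(a)\leq\eps$.

The function $\Xi$ is symmetric and $K$-bi-invariant. Since the $K$-invariant vectors of $\sigma$ are constant, $\int_K\Xi(a^{\pm1}kh)\,dk=\Xi(a)\Xi(h)$ for all $h\in H$. For $g$ close to $e$ we have $\sigma(g^{-1})1\leq2$, and so $\Xi(gh)\leq2\Xi(h)$ for all $h$. Collapsing the cells of a fine enough partition of $K$ to points, we obtain a finitely supported probability measure $\mu_0$ on $K$ with
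$$\sum_k\mu_0(k)\Xi(a^{\pm1}kh)\leq2\Xi(a)\Xi(h)\leq\eps\,\Xi(h)\qquad\text{for all }h\in H.$$
Let $\mu$ be the image of $\mu_0$ under $k\mapsto k^{-1}ak$. Then $\sum_l\mu(l)\Xi(l^{\pm1}h)\leq\eps\,\Xi(h)$ for all $h$. The Schur test gives $\|\lambda_H(\mu)\|\leq\eps$.
\end{proof}

\subsection{Raising the level}

\begin{notation}\label{N:rank}
For the rest of the section, $\Omega$ is a coupling of $\Gamma$ with a unimodular group $G$, and $\Lambda$ is a countable exact group with a filtration $(\I_k)$ of length $r$. We let $N=B\rtimes\Lambda$, where $B$ is abelian and the action preserves the trace. Finally, $p\in N$ is a non-zero projection and $\pi:L(\Gamma)\to pNp$ is a unital $*$-homomorphism. Put $U_\gamma=\pi(u_\gamma)$ and
$$\omega_g(S)=\int_Y\|\Pi_S(U_{c(g,y)})\|_2^2\,dy,\qquad g\in G,\ S\subset\Lambda.$$
Thus $\omega_g$ is a measure on $\Lambda$ of total mass $\tau(p)$. A set $E\subset G$ {\bf escapes} an ideal $\I$ if $\inf_{g\in E}\omega_g(S)=0$ for every $S\in\I$.
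\end{notation}

\begin{lemma}\label{L:move}
For every compact $K\subset G$ and $\eps>0$ there is a finite set $F\subset\Lambda$ such that
$$\omega_{kgk'}(S)^{1/2}\leq\omega_g(FSF)^{1/2}+4\eps\qquad\text{for all }k,k'\in K,\ g\in G,\ S\subset\Lambda.$$
\end{lemma}

\begin{proof}
Take $\Phi$ as in \eqref{E:tight}. By Kaplansky's theorem there are contractions $a_\gamma\in N$, $\gamma\in\Phi$, with Fourier support in a finite symmetric set $F$, such that $\|a_\gamma-U_\gamma\|_2\leq\eps$. Put $a_\gamma=0$ for $\gamma\notin\Phi$. By the cocycle identity, the function $y\mapsto U_{c(kgk',y)}$ is within $4\eps$, in $L^2(Y;L^2(N))$, of
$$y\mapsto a_{c(k,gk'y)}\,U_{c(g,k'y)}\,a_{c(k',y)}.$$
It remains to note that $\Pi_S(a_\gamma xa_{\gamma'})=\Pi_S(a_\gamma\Pi_{FSF}(x)a_{\gamma'})$ for all $x\in L^2(N)$.
\end{proof}

The next proposition is the central estimate of the paper.

\begin{proposition}\label{P:raise}
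Let $0\leq k\leq r$, and suppose that $E\subset G$ escapes $\I_{k-1}$. Let $D,K<G$ be subgroups commuting with $E$, with $K$ compact, which satisfy condition (2) of Definition \ref{D:chain}. Then $DE$ escapes $\I_k$.
\end{proposition}

\begin{proof}
We have $KDKE=K(DE)K$. By Lemma \ref{L:move}, it is therefore enough to show that $KDKE$ escapes $\I_k$. Fix $S\in\I_k$, let $\kappa$ be its constant, and let $\eps>0$. We make four choices, in this order.
\begin{enumerate}
\item[(i)] Choose a finitely supported probability measure $\mu$ on $KDK$ with $\|\lambda_G(\mu)\|\leq\eps$. Take $\Phi\subset\Gamma$ as in \eqref{E:tight} for the support of $\mu$.
\item[(ii)] By Lemma \ref{L:locref}, choose a complete contraction $\theta$ from the span of $\{U_\gamma\mid\gamma\in\Phi\}$ to $B\rtimes_r\Lambda$ such that $a_\gamma=\theta(U_\gamma)$ satisfies $\|a_\gamma-U_\gamma\|_2\leq\eps$. Put $a_\gamma=0$ for $\gamma\notin\Phi$. There are a finite set $C\subset\Lambda$ and $d\geq1$ such that each $a_\gamma$ is within $\eps$, in operator norm, of a sum $\sum_{s\in C}b_sv_s$ with $b_s\in B$ and $\sum_s\|b_s\|\leq d$.
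\item[(iii)] Choose $T\in\I_{k-1}$, $\xi$ and $\eta$ as in Definition \ref{D:filt}, for $C$ and $\delta=\eps/d$.
\item[(iv)] Using Lemma \ref{L:move} and the assumption on $E$, choose $g\in E$ such that $\omega_g(T)\leq(\eps/d)^2$ and $\omega_{lg}(T)\leq\eps$ for all $l$ in the support of $\mu$.
\end{enumerate}

Let $\mathcal H=L^2(N)\otimes\ell^2(\Lambda)$, with the $N$-$N$-bimodule structure
$$bv_s\cdot(x\otimes\zeta)\cdot x'=bv_sxx'\otimes\lambda_s\zeta.$$
It is isomorphic to $L^2(N)\otimes_BL^2(N)$. As $B$ is amenable, it is weakly contained in the coarse bimodule. For $l$ in the support of $\mu$, define a contraction $W_l$ on $L^2(Y;\mathcal H)$ by
$$(W_l\zeta)(ly)=a_{c(l,gy)}\,\zeta(y)\,a_{c(l,y)}^*.$$

\smallskip
{\bf Claim.} $\|\sum_l\mu(l)W_l\|\leq\eps$.

\smallskip
{\it Proof of the claim.} Let $\sigma_l$ be the Koopman operator of $l$ on $L^2(Y)$. For $\gamma,\gamma'\in\Phi$ put
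$$R_{\gamma,\gamma'}=\sum_l\mu(l)\,\sigma_l\circ1_{\{y\,\mid\, c(l,gy)=\gamma,\ c(l,y)=\gamma'\}}\in\mathbb B(L^2(Y)).$$
We use first the weak containment, and then the fact that $\theta$ and $\pi$ are complete contractions. This gives
$$\Big\|\sum_l\mu(l)W_l\Big\|\leq\Big\|\sum_{\gamma,\gamma'\in\Phi}R_{\gamma,\gamma'}\otimes a_\gamma\otimes\overline{a_{\gamma'}}\Big\|_{\min}\leq\Big\|\sum_{\gamma,\gamma'\in\Phi}R_{\gamma,\gamma'}\otimes\lambda_\gamma\otimes\lambda_{\gamma'}\Big\|.$$
Call the last operator $W$; it acts on $L^2(Y\times\Gamma\times\Gamma)$. For $f$ in this space, define $f^\sharp\in L^2(Y\times\Gamma)=L^2(\Omega)$ by $f^\sharp(y,t)=\|f(y,\cdot,t)\|_{\ell^2(\Gamma)}$. The triangle inequality gives $(Wf)^\sharp\leq\lambda^\Omega(\mu)f^\sharp$ pointwise. Hence $\|W\|\leq\|\lambda^\Omega(\mu)\|=\|\lambda_G(\mu)\|\leq\eps$. \hfill$\square$

\smallskip
Define contractions $V_\xi,V_\eta:L^2(N)\to\mathcal H$ by
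$$V_\xi(bv_h)=bv_h\otimes\xi(h),\qquad V_\eta(bv_h)=bv_h\otimes\eta(h).$$
Condition (b) and positivity give
\begin{equation}\label{E:pair}
\kappa\|\Pi_{S\setminus T}(x)\|_2^2\leq\langle V_\xi x,V_\eta x\rangle,\qquad x\in L^2(N).
\end{equation}
Let $s\in C$ and $b\in B$. By condition (a) and the orthogonality of distinct Fourier components, both $\|V_\xi(bv_sx)-bv_sV_\xi(x)\|$ and $\|V_\eta(xbv_s)-V_\eta(x)bv_s\|$ are at most $\|b\|(\delta\|x\|_2+2\|\Pi_Tx\|_2)$. By (ii), for every $\gamma\in\Gamma$,
\begin{equation}\label{E:inter}
\|V_\xi(a_\gamma x)-a_\gamma V_\xi(x)\|,\ \ \|V_\eta(xa_\gamma)-V_\eta(x)a_\gamma\|\ \leq\ 3\eps\|x\|_2+2d\|\Pi_Tx\|_2.
\end{equation}

Put $x(y)=U_{c(g,y)}$ and $z_l(y)=U_{c(lg,y)}$. Because $lg=gl$, the cocycle identity yields two expressions for $z_l$:
$$z_l(y)=U_{c(l,gy)}\,x(y)=x(ly)\,U_{c(l,y)}.$$
Replacing $U_{c(l,\cdot)}$ by $a_{c(l,\cdot)}$ in either expression causes an error of at most $2\eps$ in $L^2(Y;L^2(N))$. By \eqref{E:inter} and (iv), it follows that in $L^2(Y;\mathcal H)$
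\begin{itemize}
\item $V_\xi z_l$ is within $7\eps$ of $y\mapsto a_{c(l,gy)}V_\xi(x(y))$, and
\item $V_\eta z_l$ is within $7\eps$ of $y\mapsto V_\eta(x(ly))\,a_{c(l,y)}$.
\end{itemize}
All these vectors have norm at most $1$. Integrating \eqref{E:pair}, we obtain
$$\kappa\,\omega_{lg}(S\setminus T)\leq\langle V_\xi z_l,V_\eta z_l\rangle\leq14\eps+\operatorname{Re}\langle W_lV_\xi x,V_\eta x\rangle.$$
Now average over $l$, and use the claim and (iv):
$$\sum_l\mu(l)\,\omega_{lg}(S)\leq\eps+15\eps/\kappa.$$
Since $\kappa$ does not depend on $\eps$, the proposition follows.
\end{proof}

\subsection{The rank inequality and its equality case}

\begin{theorem}\label{T:rank}
In the setting of Notation \ref{N:rank}, let $(D_j,K_j)_{j=1}^s$ be a chain in $G$, with $s\geq1$. Then $s\leq r$. If $s=r$, then there is $S\in\I_1$ such that $\inf_{a\in D_1}\omega_a(S)>0$.
\end{theorem}

\begin{proof}
No set escapes $\I_r$, since $\omega_g(\Lambda)=\tau(p)$ for all $g$. The set $\{e\}$ escapes $\I_{-1}$. By Proposition \ref{P:raise} and induction, $D_j\cdots D_1$ escapes $\I_{j-1}$ for all $j\leq\min(s,r+1)$. Hence $s\leq r$. If $s=r$ and $D_1$ escaped $\I_1$, the same induction would show that $D_r\cdots D_1$ escapes $\I_r$, which is impossible.
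\end{proof}

\section{From tensor decompositions to subgroups}\label{S:tensor}

The main result of this section supplies the hypotheses of Theorem \ref{T:DHI}.

\begin{theorem}\label{T:tensor}
Let $\Gamma$ and $G$ be as in Theorem \ref{C}, and let $M=L(\Gamma)=P_1\ovt P_2$. Then there are subgroups $\Sigma_1,\Sigma_2<\Gamma$ and a partition $S_1\sqcup S_2=\{1,\dots,n\}$ such that, for $j=1,2$,
\begin{enumerate}
\item $P_j\prec_M^sL(\Sigma_j)$ and $L(\Sigma_j)\prec^s_MP_j$;
\item $\Sigma_j$ admits a coupling with $G_{S_j}$.
\end{enumerate}
\end{theorem}

\subsection{The partial flip}
We begin with a consequence of Theorem \ref{T:rank}, stated so that it also serves for Theorem \ref{F}. Given a II$_1$ factor $M=P_1\ovt P_2$, define embeddings $\rho,\rho':M\to M\ovt M$ by
$$\rho(x_1x_2)=x_1\otimes x_2,\qquad\rho'(x_1x_2)=x_2\otimes x_1\qquad(x_j\in P_j).$$
The partial flip is the automorphism $x\otimes x'\mapsto\rho(x)\rho'(x')$ of $M\ovt M$.

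\begin{proposition}\label{P:flip}
Let $\Omega$ be a coupling of $\Gamma$ with $G=G_1\times\dots\times G_n\in\mathscr G$. Let $N=B\rtimes\Lambda$, where $B$ is abelian and $\Lambda$ is exact with a filtration of length $\rk G$. Suppose that $L(\Gamma)\subset M\subset pNp$ are unital inclusions, where $M=P_1\ovt P_2$ is a II$_1$ factor.

Then for every $i$ there are a subgroup $D<G_i$ with property $(*)$ and a finite set $F\subset\Lambda$ such that
$$\inf_{a\in D}\int_Y\Big(\|(1\otimes\Pi_F)\rho(u_{c(a,y)})\|_2^2+\|(\Pi_F\otimes1)\rho(u_{c(a,y)})\|_2^2\Big)\,dy>0.$$
\end{proposition}

\begin{proof}
The space $\Omega\times\Omega$ is a coupling of $\Gamma\times\Gamma$ with $G\times G$. The partial flip restricts to a homomorphism from $L(\Gamma\times\Gamma)$ into a corner of $(B\ovt B)\rtimes(\Lambda\times\Lambda)$, which sends $u_{(\gamma,e)}$ to $\rho(u_\gamma)$. By Lemma \ref{L:chain}, $G\times G$ has a chain of length $2\rk G$ with $D_1=D\times\{e\}$, where $D<G_i$ has property $(*)$. By Lemma \ref{L:perm}(2), $\Lambda\times\Lambda$ has a filtration of the same length, in which every member of $\I_1$ lies in $(\Lambda\times F)\cup(F\times\Lambda)$ for some finite $F$. Now apply the equality case of Theorem \ref{T:rank}.
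\end{proof}

\subsection{Notation and outline of the proof of Theorem \ref{T:tensor}}
From now on $M=L(\Gamma)=P_1\ovt P_2$. Fix a coupling $\Omega=Y\times\Gamma$ of $\Gamma$ with $G$ such that $G\curvearrowright Y$ is ergodic. Put
$$\cM=L^\infty(Y)\ovt M,\qquad\cN_j=L^\infty(Y)\ovt\langle M,e_{P_j}\rangle.$$
These algebras act on $L^2(\cM)=L^2(\Omega)$, where $(\lambda^\Omega_g\zeta)(gy)=u_{c(g,y)}\zeta(y)$. The action $\beta_g=\operatorname{Ad}\lambda^\Omega_g$ preserves $\cM$, $\cN_j$ and their traces, and it fixes $JMJ$ pointwise. On the Fourier coefficients of elements of $\cM$ it is given by the {\it conjugation action}
$$g*(y,\gamma)=(gy,\,c(g,y)\gamma c(g,y)^{-1})$$
of $G$ on $Y\times\Gamma$.

\begin{lemma}\label{L:erg}
Every $f\in L^2(Y\times\Gamma)$ which is invariant under the conjugation action is a multiple of $1_{Y\times\{e\}}$. In particular, the $\beta$-invariant elements of $\cM$ are scalar.
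\end{lemma}

\begin{proof}
Define $\tilde f:\Omega\to\ell^1(\Gamma)$ by $\tilde f(y,s)(\gamma)=|f(y,s\gamma s^{-1})|^2$. This map is $G$-invariant, so it is a function on $X$. Its norm is constant by ergodicity, and $\tilde f(xt)(\gamma)=\tilde f(x)(t\gamma t^{-1})$ for $t\in\Gamma$. Thus $\int_X\tilde f$ is a summable class function on $\Gamma$. As $\Gamma$ is icc, $f$ is supported on $Y\times\{e\}$, where it is constant by ergodicity.
\end{proof}

The proof has five steps. Step 1 splits $G$ as $H_1\times H_2$, where $H_j$ fixes many finite trace projections of $\cN_j$. Step 2 constructs subgroups $\Sigma_j(y)$ from the conjugation action, and Step 3 shows that $P_j$ embeds into $L(\Sigma_j(y))$. Step 4 produces the couplings, and Step 5 uses them to reverse the embeddings.

\subsection{Step 1}

\begin{lemma}\label{L:step1}
There is a partition $S_1\sqcup S_2=\{1,\dots,n\}$ such that, with $H_j=G_{S_j}$, the $H_j$-invariant projections of finite trace in $\cN_j$ have supremum $1$, for $j=1,2$.
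\end{lemma}

\begin{proof}
Call a normal subgroup $H<G$ {\it $j$-bounded} if it fixes a non-zero element of $L^2(\cN_j)_+$. We first show that each $G_i$ is $1$-bounded or $2$-bounded.

By \cite{Fu99b} (see also \cite[Notation 5.1]{DHI19}), we can find the following data: a group $\Lambda$ which is the product of a lattice in $G$ and a finite cyclic group; a free probability measure preserving action $\Lambda\curvearrowright X'$; and a free action of $\Gamma$ on a non-null set $X_0\subset X'$ whose orbits are the intersections of the $\Lambda$-orbits with $X_0$. Thus $M\subset pNp$, where $N=L^\infty(X')\rtimes\Lambda$ and $p=1_{X_0}$. The group $\Lambda$ is exact, and it has a filtration of length $\rk G$ by Proposition \ref{P:alg} and Lemma \ref{L:perm}. Take $D<G_i$ and $F\subset\Lambda$ as in Proposition \ref{P:flip}.

For fixed $h\in\Lambda$, the sets $\{x\in X_0\mid\gamma x=hx\}$, $\gamma\in\Gamma$, are disjoint. Hence $\sum_{\gamma}\|\Pi_F(u_\gamma)\|_2^2\leq|F|$. The compression of $\Pi_F$ to $L^2(M)$ is therefore of trace class, and so is its compression $T_j$ to $L^2(P_j)$. In particular, $1\otimes T_2$ is a square integrable element of $\langle M,e_{P_1}\rangle=P_1\ovt\mathbb B(L^2(P_2))$. By \eqref{E:basic},
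$$\|(1\otimes\Pi_F)\rho(u_\gamma)\|_2^2=\tau(p)^2\,\Tr\big((1\otimes T_2)\,u_\gamma e_{P_1}u_\gamma^*\big).$$
A symmetric formula holds for $\Pi_F\otimes1$. So the conclusion of Proposition \ref{P:flip} reads
$$\inf_{a\in D}\Big(\langle\beta_a(e_{P_1}),1\otimes T_2\rangle_{L^2(\cN_1)}+\langle\beta_a(e_{P_2}),T_1\otimes1\rangle_{L^2(\cN_2)}\Big)>0.$$
Property $(*)$, applied to $\cN_1\oplus\cN_2$, shows that $G_i$ is $j$-bounded for some $j$. Choose the partition so that $G_i$ is $j$-bounded for all $i\in S_j$.

Next, let $H$ be $j$-bounded. The $H$-invariant projections of finite trace in $\cN_j$ form a directed set, whose supremum $z$ is non-zero. As $H$ is normal, $z$ is $G$-invariant. For $u\in\mathcal U(P_{3-j})$, the unitary $JuJ$ lies in $\cN_j$ and is fixed by $\beta$, so it commutes with $z$. Like every element of $\cN_j$, $z$ also commutes with $JP_jJ$. Hence $z\in\cM$, and $z=1$ by Lemma \ref{L:erg}.

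It follows that $\av_HT\neq0$ for every non-zero $T\in L^2(\cN_j)_+$. Applying the commuting projections $\av_{G_i}$, $i\in S_j$, successively to $e_{P_j}$, we see that $H_j$ is $j$-bounded. The previous paragraph now gives the conclusion.
\end{proof}

\subsection{Step 2}
For $j=1,2$, let $Z_j\subset Y\times\Gamma$ be the essential union of the sets of finite measure that are invariant under the conjugation action of $H_{3-j}$. Since $H_{3-j}$ is normal, $Z_j$ is invariant under the conjugation action of $G$. Put
$$\Sigma_j(y)=\{\gamma\in\Gamma\mid(y,\gamma)\in Z_j\}.$$

\begin{lemma}\label{L:step2}
For almost every $y$, the sets $\Sigma_1(y)$ and $\Sigma_2(y)$ are subgroups of $\Gamma$ with trivial intersection. Moreover, every $H_{3-j}$-invariant element of $L^1(\cM)$ belongs to $L^1(\cL_j)$, where $\cL_j=\int_Y^\oplus L(\Sigma_j(y))\,dy\subset\cM$.
\end{lemma}

\begin{proof}
The cardinality of the fibers of an $H_{3-j}$-invariant subset of $Y\times\Gamma$ is an $H_{3-j}$-invariant function on $Y$. So $Z_j$ is a countable union of invariant sets with fibers of bounded size, and it contains every invariant set with finite fibers. Fiberwise products and inverses of such sets are again of this kind, and so is $Y\times\{e\}$. Hence $\Sigma_j(y)$ is a subgroup.

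The Fourier coefficients of an $H_{3-j}$-invariant element of $L^1(\cM)$ form an invariant function $f$ on $Y\times\Gamma$ with $f(y,\cdot)\in c_0(\Gamma)$. The sets $\{|f|\geq\eps\}$ have finite fibers, so $f$ is supported on $Z_j$. This proves the last assertion.

Finally, suppose that the $G$-invariant set $Z=(Z_1\cap Z_2)\setminus(Y\times\{e\})$ is not null. By the definition of $Z_1$ and $Z_2$, both $\av_{H_1}$ and $\av_{H_2}$ send non-zero positive elements of $L^2(Z)$ to non-zero positive elements of $L^2(Z)$. They commute, so $L^2(Z)$ contains a non-zero $G$-invariant vector. This contradicts Lemma \ref{L:erg}.
\end{proof}

\subsection{Step 3}

\begin{lemma}\label{L:step3}
For $j=1,2$ and almost every $y$, the algebra $P_j'\cap\langle M,e_{L(\Sigma_j(y))}\rangle$ contains a sequence of finite trace projections increasing to $1$.
\end{lemma}

\begin{proof}
By symmetry we may take $j=2$. We first show that $P_2\prec_{\cM}\cL_2$. Make $L^2(\cN_1)$ into an $\cM$-$P_2$-bimodule by the formula $a\cdot\zeta\cdot x=a(Jx^*J)\zeta$, where the products on the right are taken in $\cN_1$. Since
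$$L^2(\cN_1)=L^2(Y)\otimes L^2(P_1)\otimes L^2(P_2)\otimes\overline{L^2(P_2)},$$
this bimodule is a multiple of $L^2(\cM)$. It is therefore generated by its $P_2$-central vectors, and so each of its non-zero closed sub-bimodules contains a non-zero $P_2$-central vector.

Let $f\in\cN_1$ be a non-zero $H_1$-invariant projection of finite trace, and let $\mathcal K$ be the closed sub-bimodule it generates. For $x\in P_2$, the normal functional $a\mapsto\langle a\cdot f\cdot x,f\rangle=\Tr(a(Jx^*J)f)$ on $\cM$ is $H_1$-invariant. By Lemma \ref{L:step2},
$$\langle a\cdot f\cdot x,f\rangle=\langle E_{\cL_2}(a)\cdot f\cdot x,f\rangle\qquad(a\in\cM,\ x\in P_2).$$
Suppose that $P_2\nprec_\cM\cL_2$, and take $u_n\in\mathcal U(P_2)$ with $\|E_{\cL_2}(b^*u_na)\|_2\to0$ for all $a,b\in\cM$. For $x,x'\in P_2$ we get
$$|\langle u_na\cdot f\cdot xu_n^*,\ b\cdot f\cdot x'\rangle|\leq\|x\|\,\|x'\|\,\|E_{\cL_2}(b^*u_na)f\|_{2,\Tr}\to0.$$
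Thus $\langle u_n\cdot\zeta\cdot u_n^*,\zeta\rangle\to0$ for all $\zeta\in\mathcal K$. This is impossible for a non-zero central vector.

Now let $z\neq0$ be the supremum of the finite trace projections in $P_2'\cap\langle\cM,e_{\cL_2}\rangle$. This set of projections is invariant under conjugation by $\mathcal U(P_1)$. So $z$ commutes with $P_1$, $P_2$ and $L^\infty(Y)$, that is, $JzJ\in\cM$.

As $\cL_2$ is $\beta$-invariant, the unitary $\zeta\mapsto\beta_g(\zeta)$ of $L^2(\cM)$ normalizes $\langle\cM,e_{\cL_2}\rangle$ and preserves its trace. The unitary $J\lambda_g^\Omega J$ is given by $(J\lambda_g^\Omega J\zeta)(gy)=\zeta(y)u_{c(g,y)}^*$. It differs from the previous one by a unitary of $\cM$, so it has the same two properties. It also commutes with $P_2$, and therefore with $z$. Hence $JzJ$ is $\beta$-invariant, and $z=1$ by Lemma \ref{L:erg}. To conclude, take a sequence of these projections increasing to $1$ and disintegrate it over $Y$.
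\end{proof}

Fix a point $y_0$ at which Lemmas \ref{L:step2} and \ref{L:step3} hold, and put $\Sigma_j=\Sigma_j(y_0)$. Then
\begin{equation}\label{E:half}
\Sigma_1\cap\Sigma_2=\{e\}\qquad\text{and}\qquad P_j\prec_M^sL(\Sigma_j)\quad(j=1,2).
\end{equation}

\subsection{Step 4}
We return to the actions of $G$ and $\Gamma$ on $\Omega$ described in Section \ref{SS:couplings}.

\begin{lemma}\label{L:step4}
For $j=1,2$, the space $\Omega$ is a countable union of $H_j\times\Sigma_j$-invariant sets, each of which is a coupling of $\Sigma_j$ with $H_j$.
\end{lemma}

\begin{proof}
We first prove that $\Omega/\Sigma_j=Y\times\Gamma/\Sigma_j$ is covered by $H_j$-invariant sets of finite measure. Let $Z$ be the essential union of these sets. Fix $s\in\Gamma$ and $\eps>0$. For $h\in H_j$ put $\zeta_h=\lambda_h^\Omega(1\otimes u_s)$. This vector is the indicator function of $h(Y\times\{s\})$, and it is a unitary element of $\cM$.

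By Lemma \ref{L:step1}, there is an $H_j$-invariant finite trace projection $f\in\cN_j$ with $\|(1-f)\zeta_h\|_2=\|(1-f)\zeta_e\|_2\leq\eps$ for all $h\in H_j$. Choose an orthonormal family $b_1,\dots,b_d\in P_{3-j}$ such that the projection $q=\sum_ib_ie_{P_j}b_i^*$ satisfies $\|(1-q)f\|_{2,\Tr}\leq\eps$. By \eqref{E:basic}, $\|\zeta_h-q\zeta_h\|_2\leq2\eps$. Moreover,
$$(q\zeta_h)(y)=\sum_{i=1}^dx_{h,i}(y)\,b_i,\qquad\text{where }x_{h,i}(y)\in P_j\text{ and }\|x_{h,i}(y)\|\leq\|b_i\|.$$
Let $f'\in P_j'\cap\langle M,e_{L(\Sigma_j)}\rangle$ be a finite trace projection, $F\subset\Gamma$ a finite set, and $x\in P_j$ a contraction. Using \eqref{E:basic} again,
$$\|(1-\Pi_{F\Sigma_j})(xb_i)\|_2\leq\|(1-f')(b_i)\|_2+\|b_i\|\,\|(1-\Pi_{F\Sigma_j})f'\|_{2,\Tr}.$$
By Lemma \ref{L:step3}, we can make the right side as small as we like by choosing first $f'$ and then $F$. So there is a finite set $F$ with $\|(1-\Pi_{F\Sigma_j})\zeta_h\|_2\leq3\eps$ for all $h\in H_j$.

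Let $\varphi$ and $\psi$ be the indicator functions of $Y\times\{s\Sigma_j\}$ and $Y\times F\Sigma_j/\Sigma_j$. We have shown that $\langle h\varphi,\psi\rangle\geq1-9\eps^2$ for all $h\in H_j$. The complement of $Z$ carries no non-zero invariant $L^2$-function. Hence
$$1-9\eps^2\leq\langle\av_{H_j}\varphi,\psi\rangle=\langle\av_{H_j}(1_Z\varphi),\psi\rangle\leq\|1_Z\varphi\|_1.$$
Since $\eps$ and $s$ are arbitrary, $Z$ is conull.

Thus, for $j=1,2$, $\Omega$ is a countable union of $H_j\times\Sigma_j$-invariant sets $W_j$ whose fibers over $Y$ consist of a bounded number of left $\Sigma_j$-cosets. By \eqref{E:half}, a left $\Sigma_1$-coset meets a left $\Sigma_2$-coset in at most one point. So $m(W_1\cap W_2)<\infty$ for any two such sets.

Now write $\Omega=H_1\times H_2\times X$. The fiber of $W_1$ over $x\in X$ is the product of $H_1$ with a subset of $H_2$; let $w_1(x)$ be the Haar measure of that subset. Define $w_2(x)$ symmetrically. Then
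$$\int_Xw_1(x)w_2(x)\,dx=m(W_1\cap W_2)<\infty.$$
The sets $W_2$ cover $\Omega$, so $w_1<\infty$ almost everywhere. Since $H_2$ is unimodular, $w_1$ is $\Sigma_1$-invariant. Therefore the sets $W=W_1\cap\{w_1\leq R\}$, $R\in\mathbb N$, are $H_1\times\Sigma_1$-invariant and cover $W_1$, and both $W/\Sigma_1$ and $H_1\backslash W$ have finite measure. Those that are not null are the required couplings. The case $j=2$ is the same.
\end{proof}

\subsection{Step 5: completion of the proof of Theorem \ref{T:tensor}}
By \eqref{E:half} and Lemma \ref{L:step4}, it remains to prove that $L(\Sigma_j)\prec_M^sP_j$. If $f\in\cN_j$ is an $H_j$-invariant projection, then $y\mapsto\Tr(f(y))$ is an $H_j$-invariant function. By Lemma \ref{L:step1}, there is thus a countable family of $H_j$-invariant projections $f$, with supremum $1$, for each of which this function is bounded. For such an $f$, define
$$\tilde f:\Omega\to\langle M,e_{P_j}\rangle,\qquad\tilde f(y,s)=u_s^*f(y)u_s.$$
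The map $\tilde f$ is $H_j$-invariant, and $\tilde f(y,st)=u_t^*\tilde f(y,s)u_t$ for $t\in\Gamma$. If $W$ is one of the couplings given by Lemma \ref{L:step4}, then
$$T_{f,W}=\int_{H_j\backslash W}\tilde f$$
is a positive element of finite trace in $L(\Sigma_j)'\cap\langle M,e_{P_j}\rangle$.

Let $p'\in L(\Sigma_j)'\cap M$ be a projection with $p'T_{f,W}p'=0$ for all $f$ and $W$. The sets $W$ cover $\Omega$, so $f(y)p'=0$ for all $f$ and almost all $y$. Hence $p'=0$. This proves that $L(\Sigma_j)\prec^s_MP_j$. \hfill$\blacksquare$

\section{Proofs of main results}

\subsection{Proof of Theorem \ref{C}}
Take $\Sigma_j$ and $S_j$ from Theorem \ref{T:tensor}. Theorem \ref{T:DHI} gives a decomposition $\Gamma=\Gamma_1\times\Gamma_2$ satisfying (1), with $\Gamma_j$ commensurable with a conjugate of $\Sigma_j$. The group $\Sigma_j$ has a coupling with $G_{S_j}$, so it is measure equivalent to every lattice in $G_{S_j}$. The same then holds for $\Gamma_j$. \hfill$\blacksquare$

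\subsection{Proofs of Theorem \ref{A} and Corollary \ref{B}}
If $L(\Gamma)$ is not prime, then by Theorem \ref{C} we have $\Gamma=\Gamma_1\times\Gamma_2$ with both factors infinite. By the Borel density theorem \cite[Chapter II, \S4]{Ma91}, the projection of $\Gamma$ to each $\mathbf G_i$ is Zariski dense. The Zariski closures of the projections of $\Gamma_1$ and $\Gamma_2$ are thus commuting normal $\Bbbk_i$-subgroups of $\mathbf G_i$, so one of them is finite. We obtain a partition $S_1\sqcup S_2=\{1,\dots,n\}$ such that $\Gamma_j\cap G_{S_j}$ has finite index in $\Gamma_j$, for $j=1,2$. Both sets are non-empty, because both groups are infinite. This contradicts irreducibility.

Next, an icc lattice in a connected semisimple Lie group with finite center and no compact factors meets the center trivially. The adjoint representation therefore realizes it as a lattice in a product of real groups of algebraic type. Irreducibility is preserved, since the center is finite. This proves Theorem \ref{A}.

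Finally, $\PSL_n(\mathcal O_S)$ is a lattice in the product of the groups $\mathrm{PGL}_n$ over the completions at the places of $S$ \cite[Chapter I, \S3]{Ma91}. It is irreducible because it injects into each factor. It is icc because its finite index subgroups are Zariski dense in $\mathrm{PGL}_n$, which has trivial center. Corollary \ref{B} follows. \hfill$\blacksquare$

\subsection{Proof of Corollary \ref{D}}
We argue as in the proof of \cite[Corollary D]{DHI19}. By induction it suffices to treat $l=2$. The group $\Gamma=\prod_i\Gamma_i$ is a lattice in a member of $\mathscr G$. By Theorem \ref{C}, the given decomposition comes from a decomposition $\Gamma=\Sigma_1\times\Sigma_2$. The projections of $\Sigma_1$ and $\Sigma_2$ to $\Gamma_i$ commute and generate $\Gamma_i$. As $\Gamma_i$ has trivial center, it is their direct product. Now $L(\Gamma_i)$ is prime, by Theorem \ref{A} or by \cite{Oz04}, so one of the two projections is trivial. Hence $\Sigma_1$ and $\Sigma_2$ are complementary subproducts of $\Gamma$. \hfill$\blacksquare$

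\subsection{Proof of Theorem \ref{E}}
We have $L(\Lambda)\otimes\mathbb M_d(\mathbb C)=\ell^\infty(\Z/d\Z)\rtimes(\Lambda\times\Z/d\Z)$. The group $\Lambda\times\Z/d\Z$ is exact, and it has a filtration of length $\rk H$ by Proposition \ref{P:alg} and Lemma \ref{L:perm}. The group $\Gamma$ has a coupling with $G$, and $G$ has a chain of length $\rk G$ by Lemma \ref{L:chain}. Theorem \ref{T:rank} gives $\rk G\leq\rk H$. The last assertion follows because $\mathrm{PGL}_n(\mathbb R)$ has rank $n-1$. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{F}}
Let $G$ be the ambient group, $B=L^\infty(X)$ and $M=B\rtimes\Gamma$. Suppose that $M=P_1\ovt P_2$ with $P_1,P_2$ II$_1$ factors. Apply Proposition \ref{P:flip} with $N=M$, $\Lambda=\Gamma$ and $\Omega=G$, so that $Y=G/\Gamma$.

Put $R_1=M\ovt B$ and $R_2=B\ovt M$, and let $\Gamma$ act on $\langle M\ovt M,e_{R_j}\rangle$ by $\operatorname{Ad}\rho(u_\gamma)$. The projections $1\otimes\Pi_F$ and $\Pi_F\otimes1$ have finite trace in these two algebras, respectively. By \eqref{E:basic}, the integral in Proposition \ref{P:flip} is a coefficient between positive vectors for the induced action of $G$ on
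$$L^\infty(G/\Gamma)\ovt\big(\langle M\ovt M,e_{R_1}\rangle\oplus\langle M\ovt M,e_{R_2}\rangle\big).$$
Property $(*)$ gives a non-zero positive $G$-invariant vector. Hence one of the spaces $L^2(\langle M\ovt M,e_{R_j}\rangle)$ contains a non-zero positive $\Gamma$-invariant vector. By symmetry we may assume that $j=1$, so that $\rho(L(\Gamma))\prec_{M\ovt M} M\ovt B$.

Since $\Gamma$ is icc and the action is free and ergodic, $L(\Gamma)'\cap M=\mathbb C$ and $B'\cap M=B$. In particular, the relative commutant of $\rho(L(\Gamma))$ in $M\ovt M$ is $\rho'(M)$. Applying \eqref{E:comm} twice gives first $1\otimes B\prec_{M\ovt M}\rho'(M)$, and then $\rho(M)\prec_{M\ovt M} M\ovt B$. As $1\otimes P_2\subset\rho(M)$, we conclude that $P_2\prec_MB$. This is impossible, because $P_2$ is a II$_1$ factor and $B$ is abelian. \hfill$\blacksquare$

\end{document}
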